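\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}\newcommand{\bP}{\mathbb P}
\newcommand{\cF}{\mathcal F}\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}\newcommand{\e}{\mathbf e}
\newcommand{\Ga}{\Gamma}\newcommand{\Lam}{\Lambda}\newcommand{\eps}{\epsilon}
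\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Individual orbits on the space of 2-lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random walks on the space of homothety classes of rank-2 discrete subgroups of $\R^d$. For every compactly supported, strongly irreducible and proximal walk, whatever its Zariski closure, and for every starting point, we prove a dichotomy: either the orbit is bounded for an arithmetic reason, or the shapes equidistribute along almost every trajectory. This answers the remaining questions on Sargent and Shapira's list of problems about $\SO(2,1)$. We deduce a general theorem on continued fractions. If a compactly supported random matrix product has a simple top Lyapunov exponent, then every analytic function of its limit direction almost surely has a normal continued fraction, unless the function is locally constant or arithmetic.
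\end{abstract}
\maketitle

\section{Introduction}

\subsection{A motivating conjecture}
Call an irrational number \emph{normal} if every finite word occurs in its continued fraction with the frequency prescribed by the Gauss measure. The following belief is classical.

\begin{conjecture}\label{conj}
Every real algebraic number of degree at least $3$ is normal.
\end{conjecture}

No such number is even known to have unbounded partial quotients. Furstenberg translated the question for totally real cubic numbers into one about a single orbit of a unit group on the space of $2$-lattices in $\R^3$; see \cite[Appendix A]{SS}. This led Sargent and Shapira to study non-amenable groups acting on the same space. They described all trajectories for Zariski dense subgroups of $\SL_3(\R)$. For subgroups of $\SO(2,1)$ they found exceptional stationary measures, and left the behaviour of individual orbits open.

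We do not prove Conjecture~\ref{conj}. We solve the problem of individual orbits, in every dimension. One consequence is a version of the conjecture in which $\Q$ is replaced by the field generated by a random badly approximable number.

\begin{theorem}\label{thm:example}
Let $\alpha=[0;n_1,n_2,\dots]$, where the $n_i$ are independent copies of a bounded, non-constant random positive integer. Almost surely, every transcendental real number which is algebraic over $\Q(\alpha)$ is either normal or lies in $\PGL_2(\Q)\alpha$.
\end{theorem}

For example $\alpha^2$, $\sqrt[3]{\alpha}$ and $\alpha+1/\alpha$ are almost surely normal, although $\alpha$ has bounded partial quotients.

\subsection{Statements of results}
Let $V$ be a Euclidean space of dimension $d\ge2$. Let $\mu$ be a compactly supported probability measure on $G=\GL(V)$, and let $\Ga$ be the group generated by its support. Put $B=(\supp\mu)^\N$ and $\beta=\mu^{\otimes\N}$, let $S$ be the shift, and write $b_n^k=b_n\cdots b_k$.

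We always assume that the first two Lyapunov exponents of $\mu$ satisfy $\lambda_1>\lambda_2$. By Oseledets' theorem, for almost every $b$ the vectors which grow under $b_n^1$ with exponent less than $\lambda_1$ form the kernel of a unit linear form $\xi_b$. Let $\kappa$ be the law of $[\xi_b]\in\bP V^*$, and let $\cF$ be the Zariski closure of its support. This is an irreducible $\Ga$-invariant variety (Lemma~\ref{lem:01}), so $\Ga$ acts on its field of rational functions.

\begin{definition}
A non-constant rational function $\phi$ on $\cF$ is \emph{arithmetic} if $\Ga\phi$ lies in finitely many orbits of $\PGL_2(\Z)$, which acts on the values of functions by M\"obius transformations.
\end{definition}

Our results on lattices need one more assumption:
\begin{equation}\tag{P}\label{P}
\text{for every non-zero $v\in V$, almost surely $\xi_b(v)\ne0$.}
\end{equation}
Both assumptions hold if $\Ga$ acts strongly irreducibly and proximally on $V$; see \cite{BQbook}.

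Let $X$ be the space of rank-2 discrete subgroups of $V$ up to scaling. We always represent a point of $X$ by a subgroup $\Lam$ of covolume one in its plane. Let $X_2=\SL_2(\R)/\SL_2(\Z)$, with Haar probability measure $m$. The \emph{shape} of $\Lam$ is its isometry class, a point of $\mathrm O_2(\R)\backslash X_2$. Each fibre of the projection $X\to\Gr_2(V)$ is a copy of $X_2$. As in \cite{SS}, a probability measure on $X$ is a \emph{natural lift} if its conditional measures on these fibres are copies of $m$.

A basis $v_1,v_2$ of $\Lam$ defines the rational function $[\eta]\mapsto\eta(v_2)/\eta(v_1)$ on $\cF$, which we call a \emph{slope} of $\Lam$. Under \eqref{P} it is non-constant, and it is well defined modulo $\PGL_2(\Z)$. Two points of $X$ are in the same \emph{class} if they have a common slope. The group $\Ga$ permutes the classes. A point is \emph{arithmetic} if its slope is, that is, if its orbit meets finitely many classes.

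\begin{theorem}\label{thm:orbits}
Assume \eqref{P} and let $x\in X$.
\begin{enumerate}[(1)]
\item If $x$ is arithmetic, then $\Ga x$ is bounded.
\item Otherwise, for $\beta$-almost every $b$, every weak-* accumulation point of $\frac1N\sum_{n=1}^N\delta_{b_n^1x}$ is a $\mu$-stationary natural lift. In particular the shapes of the $b_n^1x$ equidistribute with respect to the image of $m$.
\end{enumerate}
Moreover, an ergodic $\mu$-stationary probability measure on $X$ is either a natural lift or is carried by a $\Ga$-invariant finite union of classes.
\end{theorem}

The next theorem does not require \eqref{P}.

\begin{theorem}\label{thm:cf}
Let $\phi$ be a real analytic function on an open set $\cU\subset\bP V^*$. For $\kappa$-almost every $\xi\in\cU$, either $\phi(\xi)$ is normal, or $\phi$ agrees on a neighbourhood of $\xi$ in $\cF$ with a constant or with an arithmetic rational function.
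\end{theorem}

\begin{remark}
The measures $\kappa$ include all self-similar and self-affine measures, with no separation condition. They also include the law of the Oseledets flag of an arbitrary compactly supported random matrix product: use the representation $\bigotimes_i\wedge^iV$, where $i$ runs over the gaps in the Lyapunov spectrum. In the setting of Conjecture~\ref{conj} the acting group is diagonalisable and this flag is deterministic. That is why our method says nothing about the conjecture.
\end{remark}

\subsection{Arithmetic orbits and the embedded Poisson boundary}
For most groups there are no exceptions at all.

\begin{corollary}\label{cor:nosl2}
Suppose that $\Ga$ is strongly irreducible and proximal, and that the Lie algebra of its Zariski closure $H$ has no ideal isomorphic to $\mathfrak{sl}_2(\R)$. Then there are no arithmetic functions. Hence Theorem~\ref{thm:orbits}(2) holds for every $x\in X$.
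\end{corollary}

\begin{proof}
Let $\phi$ be arithmetic. The pairs $(g,\gamma)\in H\times\PGL_2(\R)$ with $g\phi=\gamma^{-1}\circ\phi$ form an algebraic group. It projects injectively to $H$, and its image contains a finite index subgroup of $\Ga$, so is open. This gives a homomorphism $\operatorname{Lie}H\to\mathfrak{sl}_2(\R)$ which vanishes on scalars. Since $\operatorname{Lie}H$ is semisimple modulo scalars, the homomorphism is zero, and $\Ga\phi$ is finite.

The law of $\phi(\xi_b)$ given $b_1,\dots,b_n$ is $(b_n^1\phi)_*\kappa$. These measures are atom free by Lemma~\ref{lem:01}, and converge almost surely to a Dirac mass. So there cannot be only finitely many of them.
\end{proof}

Now let $V=\R^3$ and $Q(v)=2v_1v_3-v_2^2$, and let $\cC\subset\Gr_2(\R^3)$ be the circle of planes on which $Q$ is degenerate.

\begin{corollary}\label{cor:so21}
Suppose that $\Ga$ is Zariski dense in $\SO(Q)(\R)$. For every $x\in X$ there is an ergodic, atom free, stationary probability measure $\nu_x$ such that
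\[
\frac1N\sum_{n=1}^N\delta_{b_n^1x}\to\nu_x\quad\text{almost surely,}\qquad\text{and}\qquad\frac1N\sum_{n=1}^N\mu^{*n}*\delta_x\to\nu_x .
\]
It is the natural lift of the Furstenberg measure on $\cC$, unless $x$ is arithmetic. The plane of an arithmetic point lies in $\cC$.
\end{corollary}

\begin{proof}
The Furstenberg measure is the only stationary measure on $\Gr_2(\R^3)$, and it is atom free and proximal \cite[Chapter 4]{BQbook}. So for non-arithmetic $x$ the convergence follows from Theorem~\ref{thm:orbits}.

Identify $V$ with the space of binary quadratic forms and $\cF$ with $\bP^1$. A slope has degree $2$, unless the forms in the plane have a common root, which happens exactly on $\cC$. The critical points of an arithmetic slope are permuted by a finite index subgroup of $\Ga$. This subgroup has no finite orbit on $\bP^1(\C)$, so arithmetic slopes have degree $1$.

Each plane of $\cC$ contains exactly one point of $X$ with a given slope of degree $1$. The classes met by an arithmetic orbit therefore form a product $\cC\times\Omega$, where $\Omega$ is a finite transitive $\Ga$-set. The limit measures of a stationary measure on this product project to Dirac masses on $\cC$ and to the uniform measure on $\Omega$. So the stationary measure is unique, and Breiman's law of large numbers gives the convergence.

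Finally, there are only countably many arithmetic classes (Lemma~\ref{lem:classes}), and the natural lift gives them no mass. It is therefore ergodic, by the last part of Theorem~\ref{thm:orbits}.
\end{proof}

Corollary~\ref{cor:so21} answers parts (3), (4) and (5) of \cite[Problem 1.13]{SS} affirmatively. The other three parts were answered by Gorodnik, Li and Sert \cite{GLS}. The invariant circle found in \cite[Theorem 1.10]{SS} is a single arithmetic class.

The corollary also applies to orthogonal lattices. Let $\Ga<\SO(Q)(\Z)$ be any Zariski dense subgroup and let $v\in\Z^3$ satisfy $Q(v)\ne0$. Then the shapes of $\Z^3\cap(\gamma v)^\perp={}^t\gamma^{-1}(\Z^3\cap v^\perp)$, $\gamma\in\Ga$, are dense. Thus \cite[Conjecture 1.1]{SS} holds along every thin orbit.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\mu$ be the law of $\left(\begin{smallmatrix}0&1\\1&n_1\end{smallmatrix}\right)$. Then $[\xi_b]=[\alpha:1]$ and $\cF=\bP^1$. As above, an arithmetic function has degree $1$. It conjugates a Zariski dense subgroup of $\PGL_2(\Z)$ into $\PGL_2(\Z)$, so it lies in $\PGL_2(\Q)$. Almost surely $\alpha$ is transcendental. Each number in the statement is then the value at $\alpha$ of a non-constant algebraic function defined over $\Q$ and analytic on an interval with rational endpoints. Apply Theorem~\ref{thm:cf} to these countably many functions.
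\end{proof}

We now compare these results with earlier work. When $\Ga$ is a lattice in $\SO(n,1)$, Bersudsky and Shah \cite{BS} determined the distribution of orbits ordered by norm, and so proved \cite[Conjecture 1.1]{SS}. Lattices in an irreducible $\SL_2(\R)$ are treated in \cite{BKL}. For random walks on $\SL_2(\R)$, the paper \cite{GLS} classifies stationary measures on many homogeneous bundles and proves equidistribution for starting points above the closed orbit $\cC$.

On the Diophantine side, Simmons and Weiss \cite{SW}, following Einsiedler, Fishman and Shapira \cite{EFS}, proved normality of typical points for self-similar measures and for certain systems of M\"obius maps. See \cite{PSS,BHZ} for later developments. In our language the one-dimensional results among these concern $d=2$ and M\"obius functions $\phi$, for which the lattice performs an ordinary random walk on $X_2$. For other $\phi$ it does not. Curved images of Lebesgue measure were treated by Shah \cite{Sh}, and digit expansions of smooth images of fractal measures by Hochman and Shmerkin \cite{HS}.

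Our proof rests on the exponential drift of Benoist and Quint \cite{BQ1,BQ2}, which Sargent and Shapira adapted to $X$, and on contracted functions in the style of Eskin and Margulis \cite{EM}. For $\SO(2,1)$ the diagonal of $X\times X$ is not unstable, and this was the obstacle in \cite{SS}. The main new point is that the relation of having the same slope is always unstable (\S\ref{sec:contract}). A compactness argument (\S\ref{sec:atoms}) converts this into non-atomicity along the fibres, with no use of the structure of the Zariski closure.

\begin{problem}
Is there a dichotomy like Theorem~\ref{thm:orbits} for lattices of rank $k\ge3$, with a suitable stability condition to prevent escape of mass? Does Theorem~\ref{thm:cf} extend to analytic maps into $\R^k$ and arbitrary diagonal flows?
\end{problem}

\section{Generalities}

We write $s\ll t$ for $s\le Ct$, and $s\asymp t$ for $s\ll t\ll s$. Unless stated otherwise, constants depend only on $\mu$. The averaging operator is $\mathrm Af(y)=\int f(gy)\,d\mu(g)$.

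\subsection{A restatement and the structure of the paper}\label{ssec:restate}
Let $E$ be the compact space of orthonormal pairs $\e=(e,e')$ in $V$. The group $G$ acts on $E$ through the Gram--Schmidt process. Put
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
\sigma(g,\e)=\log\frac{\|ge\|^2}{\|ge\wedge ge'\|},\quad
\zeta(g,\e)=\frac{\langle ge,ge'\rangle}{\|ge\|^2}.
\]
In the bases $\e$ and $g\e$, the restriction of $g$ to the plane of $\e$ is a positive multiple of
\[
p(g,\e)=a_{\sigma(g,\e)}u_{\zeta(g,\e)} .
\]
So $G$ acts on $Y=E\times X_2$ by $g(\e,L)=(g\e,p(g,\e)L)$. Embedding $L$ in $V$ by means of $\e$ gives a proper, surjective, equivariant map $Y\to X$. We pull back classes and functions from $X$ to $Y$ without changing notation.

Let $\nu$ be an ergodic stationary probability measure on $Y$, with projection $\bar\nu$ to $E$. For a two-sided sequence $b$ with law $\mu^{\otimes\Z}$, the limit measure $\nu_b=\lim b_0b_{-1}\cdots b_{-n}\nu$ exists almost surely and depends only on $b^-=(b_n)_{n\le0}$. The measure $\hat\nu=\int\delta_b\otimes\nu_b\,d\mu^{\otimes\Z}(b)$ is invariant and ergodic under the invertible map $T(b,y)=(Sb,b_1y)$; see \cite[Chapter 2]{BQbook}. We call $(b^-,y)$ the \emph{past} of $(b,y)$ and $(b_n)_{n\ge1}$ its \emph{future}. Under $\hat\nu$ they are independent. Disintegrating $\nu_b$ over $E$ gives probability measures $\nu_{b,\e}$ on $X_2$, and almost surely
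\begin{equation}\label{eq:equiv}
\nu_{Sb,\,b_1\e}=p(b_1,\e)\,\nu_{b,\e}.
\end{equation}

\begin{theorem}\label{thm:full}
Assume \eqref{P}, and let $\nu$ be an ergodic stationary probability measure on $Y$.
\begin{enumerate}[(a)]
\item If the measures $\nu_{b,\e}$ are almost surely non-atomic, then $\nu=\bar\nu\otimes m$.
\item If $\nu$ gives zero mass to every class, then the $\nu_{b,\e}$ are almost surely non-atomic.
\item If $y\in Y$ is not arithmetic, then almost surely every accumulation point of $\frac1N\sum_{n=1}^N\delta_{b_n^1y}$ is the product of a stationary probability measure on $E$ with $m$.
\end{enumerate}
\end{theorem}

This implies Theorem~\ref{thm:orbits}. Part (1) holds because classes are compact (Lemma~\ref{lem:classes}), and part (2) follows from (c). An ergodic stationary measure on $X$ lifts to one on $Y$, since the fibres are compact. If it charges some class, then by stationarity the finitely many classes of maximal mass are permuted by $\Ga$, and by ergodicity they carry the measure. If not, (a) and (b) apply.

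We prove (a) in \S\ref{sec:drift}. The contracted functions are built in \S\ref{sec:contract}, and are used to prove (b) in \S\ref{sec:atoms} and (c) in \S\ref{sec:traj}. In these four sections we assume \eqref{P}. Theorem~\ref{thm:cf} is proved in \S\ref{sec:cf}.

\subsection{The boundary map}
Write $\eta g=\eta\circ g$ for $\eta\in V^*$, and put $\lambda=(\lambda_1-\lambda_2)/2$. By Oseledets' theorem, for almost every $b$ and all large $n$ the matrix $g=b_n^1$ satisfies
\begin{equation}\label{eq:osel}
\|g\|=e^{\lambda_1n+o(n)},\qquad
\|g|_{\ker\xi_b}\|\le e^{-\lambda n}\|g\|,\qquad
\xi_{S^nb}\,g=\pm e^{\lambda_1n+o(n)}\xi_b .
\end{equation}
Since $[\xi_b]=[\xi_{S^nb}\,b_n^1]$, martingale convergence gives, for every Borel set $Z\subset\bP V^*$,
\begin{equation}\label{eq:levy}
\kappa\bigl(Z(b_n^1)^{-1}\bigr)\to\mathbf 1_Z([\xi_b])\quad\text{almost surely.}
\end{equation}

\begin{lemma}\label{lem:01}
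The variety $\cF$ is irreducible and $\Ga$-invariant, and $\kappa$ gives zero mass to its proper algebraic subsets.
\end{lemma}

\begin{proof}
Consider the irreducible algebraic sets of positive mass and of least dimension. Two distinct ones meet in a null set, so one of them, $Z$, has maximal mass. Since $\kappa(Z)=\int\kappa(Zg^{-1})\,d\mu^{*n}(g)$, we have $\kappa(Z(b_n^1)^{-1})=\kappa(Z)$ almost surely. By \eqref{eq:levy}, $\kappa(Z)=1$. Proper algebraic subsets of $Z$ are null by the choice of the dimension, so $Z=\cF$. Also $\cF g=\cF$ for $\mu$-almost every $g$, hence for all $g\in\supp\mu$.
\end{proof}

\subsection{Growth of polynomials}
View $\Sym^kV$ as the space of homogeneous polynomials of degree $k$ on $V^*$, so that $(gf)(\eta)=f(\eta g)$. Let $R_k$ be its quotient by the polynomials which vanish on $\cF$. We norm $R_k$ by the supremum over unit vectors above $\cF$. Condition \eqref{P} says that $R_1=V$.

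By Lemma~\ref{lem:01}, a non-zero element of $R_k\otimes\C$ is non-zero almost everywhere. In particular products of non-zero elements are non-zero. Compactness of the unit spheres now gives, for fixed $k$ and $l$,
\begin{gather}
\|ff'\|\asymp\|f\|\,\|f'\|\qquad(f\in R_k\otimes\C,\ f'\in R_l\otimes\C),\label{eq:mult}\\
\lim_{\eps\to0}\ \sup_{f\in R_k,\ \|f\|=1}\beta\{b:|f(\xi_b)|\le\eps\}=0.\label{eq:small}
\end{gather}

\begin{lemma}\label{lem:growth}
For each $k\ge1$, uniformly over non-zero $f\in R_k$,
\[
\frac1n\int\log\frac{\|gf\|}{\|f\|}\,d\mu^{*n}(g)\to k\lambda_1 .
\]
If $\cF$ is not a point, the action on $R_k$ has a simple top exponent and satisfies \eqref{P}. Its limit form is proportional to evaluation at $\xi_b$.
\end{lemma}

\begin{proof}
By \eqref{eq:osel}, with error terms which do not depend on $f$,
\[
e^{k\lambda_1n+o(n)}\|f\|\ \ge\ \|b_n^1f\|\ \ge\ |(b_n^1f)(\xi_{S^nb})|=e^{k\lambda_1n+o(n)}|f(\xi_b)|.
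\]
So by \eqref{eq:small}, $\frac1n\log(\|b_n^1f\|/\|f\|)\to k\lambda_1$ in probability, uniformly in $f$. These variables are bounded, which proves the first claim. The second exponent of $R_k$ is at most that of $\Sym^kV$, which is $(k-1)\lambda_1+\lambda_2$. The displayed inequality then identifies the slow hyperplane with $\{f:f(\xi_b)=0\}$.
\end{proof}

\section{The drift argument -- Proof of Theorem \ref{thm:full}(a)}\label{sec:drift}

For $\omega=(b,\e,L)$ write $\sigma(\omega)=\sigma(b_1,\e)$, and for $h\in\SL_2(\R)$ write $h\omega=(b,\e,hL)$. We have $\|ge\wedge ge'\|\le\|\wedge^2g\|$, so Lemma~\ref{lem:growth} gives
\begin{equation}\label{eq:pos}
\int\sigma\,d\hat\nu\ge\lambda_1-\lambda_2=2\lambda .
\end{equation}
We use the following consequence of \eqref{eq:pos} and Poincar\'e recurrence several times.
\begin{equation}\tag{R}\label{R}
\parbox{0.85\textwidth}{On any probability preserving extension of $(\hat\nu,T)$, a real valued measurable function with $f\circ T=e^{k\sigma}f$, where $k\ne0$, vanishes almost everywhere.}
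\end{equation}

\subsection{Leafwise measures}
Let $\ell_\omega$ be the leafwise measure of $\nu_{b,\e}$ at $L$ along the flow $u_s$. It is a Radon measure on $\R$, defined up to a scalar, and is a measurable function of the past of $\omega$. We recall its properties from \cite[\S4]{BQ1} and \cite[\S6]{EL}.
\begin{enumerate}[\bfseries L1:]
\item The support of $\ell_\omega$ contains $0$. We may therefore normalise $\ell_\omega$ by the integral of a fixed tent function, and regard it as a point of a separable metric space.
\item If $\omega$ and $u_s\omega$ lie in a suitable conull set, then $\ell_{u_s\omega}$ is proportional to the translate of $\ell_\omega$ by $-s$.
\item The measures $\nu_{b,\e}$ are almost surely $u_\R$-invariant if $\ell_\omega$ is almost surely Lebesgue measure.
\end{enumerate}
By \eqref{eq:equiv}, $\ell_{T\omega}$ is almost surely the image of $\ell_\omega$ under multiplication by $e^{\sigma(\omega)}$.

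\subsection{Resampling the recent past}
Consider pairs $\theta=(\omega,r)$ with $r\in\R$, the measure $\hat\nu\otimes dr$, and the measure preserving map $\widehat T(\omega,r)=(T\omega,r+\sigma(\omega))$. We count $r$ as part of the past. Let $\ell(\theta)$ be the image of $\ell_\omega$ under multiplication by $e^{-r}$. Then $\ell\circ\widehat T=\ell$.

As in \cite[\S2]{BQ1}, we replace $r$ by a clock which increases at each step:
\[
\tau(\theta)=\sup_{j\ge0}\bigl(r(\widehat T^{-j}\theta)+\lambda j\bigr).
\]
By \eqref{eq:pos} it is finite almost everywhere. It depends only on $(b^-,\e,r)$. Moreover $\tau\ge r$ and $\tau\circ\widehat T=\max(r+\sigma,\tau+\lambda)$, so
\begin{equation}\label{eq:clock}
\lambda\le\tau\circ\widehat T-\tau\ll1 .
\end{equation}
Almost every $\widehat T$-orbit meets $\Sigma_t=\{\tau\circ\widehat T^{-1}\le-t<\tau\}$ exactly once. These sets have the same finite positive measure, and moving along orbits gives a measure preserving bijection $\theta\mapsto\theta_t$ from $\Sigma_0$ to $\Sigma_t$. We normalise the measure of $\Sigma_0$ to be one.

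For $t\in\N$, let $\cQ_t$ be the $\sigma$-algebra on $\Sigma_0$ generated by the past of $\theta_t$. These $\sigma$-algebras decrease with $t$. For $c\in B$ define $\theta[t,c]\in\Sigma_0$ as follows: replace the future of $\theta_t$ by $c$, then move forward to $\Sigma_0$. Membership of $\Sigma_t$ depends only on the past, so given $\cQ_t$ the future of $\theta_t$ has law $\beta$. Hence for measurable $K\subset\Sigma_0$ and almost every $\theta$,
\begin{equation}\label{eq:cond}
\mathbb E(\mathbf 1_K\mid\cQ_t)(\theta)=\beta\{c:\theta[t,c]\in K\}.
\end{equation}
Since $\ell$ is invariant and depends only on the past, for almost every $\theta$ we also have
\begin{equation}\label{eq:same}
\ell(\theta[t,c])=\ell(\theta)\quad\text{for all $t\in\N$ and almost every $c$.}
\end{equation}

\subsection{Constructing the displacements}
For $Z=\left(\begin{smallmatrix}z_0&z_+\\z_-&-z_0\end{smallmatrix}\right)$ put $q_Z(s)=z_+-2z_0s-z_-s^2$. Then
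\begin{equation}\label{eq:Ad}
\Ad(a_tu_s)Z=\begin{pmatrix}z_0+sz_-&e^tq_Z(s)\\e^{-t}z_-&-z_0-sz_-\end{pmatrix}.
\end{equation}
Let $\mathfrak u=\{Z:z_0=z_-=0\}$.

\begin{lemma}\label{lem:angle}
There are $C$ and $n_1$ with the following property. For all $\e$ and $Z$, the set of $c\in B$ such that
\[
|\zeta(c_n^1,\e)|\le C\quad\text{and}\quad|q_Z(\zeta(c_n^1,\e))|\ge\|Z\|/C\qquad\text{for all }n\ge n_1
\]
has measure at least $9/10$.
\end{lemma}

\begin{proof}
Put $f=z_+e^2-2z_0ee'-z_-e'^2\in R_2$. Factoring $f$ over $\C$ and using \eqref{eq:mult}, we get $\|f\|\asymp\|Z\|$. By \eqref{eq:small}, with probability at least $19/20$ we have $|\xi_c(e)|\gg1$ and $|f(\xi_c)|\gg\|Z\|$. In that case $s=\xi_c(e')/\xi_c(e)$ is bounded, and $q_Z(s)=f(\xi_c)/\xi_c(e)^2$ has size $\gg\|Z\|$.

By \eqref{eq:osel}, almost surely $\langle c_n^1v,c_n^1w\rangle/\|c_n^1\|^2\to\xi_c(v)\xi_c(w)$, uniformly over unit vectors. By Egoroff's theorem this is uniform on a set of measure $19/20$, which does not depend on $\e$ or $Z$. On the intersection of the two sets, $\zeta(c_n^1,\e)\to s$ uniformly.
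\end{proof}

\begin{lemma}\label{lem:noorbit}
If the $\nu_{b,\e}$ are almost surely non-atomic, then almost surely they give zero mass to every $u_\R$-orbit.
\end{lemma}

\begin{proof}
Choose $L$ and $L'$ independently with law $\nu_{b,\e}$. By \eqref{eq:equiv} this defines a probability preserving extension of $(\hat\nu,T)$. Let $f$ be the least $|s|$ with $L'=u_sL$, and put $f=0$ if there is no such $s$. Then $f\circ T=e^\sigma f$, so $f=0$ by \eqref{R}. Since $L\ne L'$ almost surely, they almost surely lie on different orbits.
\end{proof}

\subsection{The exponential drift}
\begin{proof}[Proof of Theorem~\ref{thm:full}(a)]
Fix $\delta>0$. By Lusin's theorem there is a compact set $K\subset\Sigma_0$ of measure at least $1-\delta$, on which $\ell$ is continuous and {\bf L2} holds. Let $K'$ be the set of $\theta\in K$ which satisfy \eqref{eq:same} and
\[
\beta\{c:\theta[t,c]\in K\}\ge9/10\quad\text{for all }t\in\N .
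\]
By \eqref{eq:cond} and Doob's maximal inequality, $K'$ has measure at least $1-11\delta$.

The conditional measure on $\Sigma_0$ given $(b,\e,r)$ is $\nu_{b,\e}$. So by Lemma~\ref{lem:noorbit}, for almost every $\theta\in K'$ there are $Z_i\to0$ with $Z_i\notin\mathfrak u$ and $\theta^i=\exp(Z_i)\theta\in K'$. Fix such a $\theta$, and let $\eps>0$.

The points $\theta^i$ and $\theta$ differ only in the lattice coordinate, so their clocks agree. We have $\theta^i_t=\exp(Z_{i,t})\theta_t$, where $Z_{i,t}$ is obtained from $Z_i$ by the adjoint action of the cocycle $p$. Put $r_t=r(\theta_t)$, so that $r_t\le-t+O(1)$, and
\[
w_i(t)=e^{-r_t}\|Z_{i,t}\| .
\]
Since $Z_i\notin\mathfrak u$, formula \eqref{eq:Ad} shows that $\|Z_{i,t}\|$ stays away from zero as $t\to\infty$. Indeed the lower left entry grows if it is non-zero, and otherwise the diagonal is constant. So $w_i(t)\to\infty$. By \eqref{eq:clock}, $\theta_t$ and $\theta_{t+1}$ are a bounded number of steps apart, so $w_i(t+1)\asymp w_i(t)$. Let $t_i$ be the least $t\ge0$ with $w_i(t)\ge\eps$. Then $t_i\to\infty$, and $w_i(t_i)\asymp\eps$ for large $i$.

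For each $i$ choose $c\in B$ such that:
\begin{enumerate}[(i)]
\item the points $\vartheta_i=\theta[t_i,c]$ and $\vartheta_i'=\theta^i[t_i,c]$ lie in $K$;
\item $\ell(\vartheta_i)=\ell(\theta)$ and $\ell(\vartheta_i')=\ell(\theta^i)$;
\item $c$ lies in the set of Lemma~\ref{lem:angle} for $Z_{i,t_i}$ and the frame $\e$ of $\theta_{t_i}$.
\end{enumerate}
Such $c$ have measure at least $7/10$. The point $\vartheta_i$ is reached after $n$ steps, where $n\gg t_i$. Thus $\vartheta_i'=\exp(Z_i')\vartheta_i$, with
\[
Z_i'=\Ad\bigl(a_{r(\vartheta_i)-r_{t_i}}\,u_{\zeta(c_n^1,\e)}\bigr)Z_{i,t_i}.
\]
The function $r$ is bounded on $K$, and $\|Z_{i,t_i}\|\asymp\eps e^{r_{t_i}}\to0$. By (iii) and \eqref{eq:Ad}, the upper right entry of $Z_i'$ has size $\asymp\eps$, with constants depending on $K$, and its other entries tend to zero.

Passing to a subsequence, $\vartheta_i\to\vartheta\in K$ and $\vartheta_i'\to u_s\vartheta\in K$, with $|s|\asymp\eps$. By (ii) and continuity on $K$,
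\[
\ell(\vartheta)=\ell(\theta)=\ell(u_s\vartheta).
\]
By {\bf L2}, $\ell(\theta)$ is proportional to its translate by $e^{-r(\vartheta)}s$. Since $\eps$ is arbitrary, it is proportional to all its translates. Since $\delta$ is arbitrary, almost surely $\ell_\omega$ has the form $e^{k(\omega)s}ds$. Here $k\circ T=e^{-\sigma}k$, so $k=0$ by \eqref{R}. By {\bf L3}, the measures $\nu_{b,\e}$ are $u_\R$-invariant.

We finish as in \cite[\S2.3]{SS}. By Dani's theorem \cite{Da}, a $u_\R$-invariant probability measure on $X_2$ equals $m$ if it gives no mass to the lattices with a non-zero horizontal vector. Let $f(\omega)$ be the length of a primitive horizontal vector of $L$, and $0$ if there is none. Then $f\circ T=e^{\sigma/2}f$, so $f=0$ by \eqref{R}. Hence $\nu_{b,\e}=m$ almost surely, and $\nu=\bar\nu\otimes m$.
\end{proof}

\section{Non-escape of mass and instability of classes}\label{sec:contract}

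\subsection{A distance between slopes}
Let $\hgt(x)$ be the reciprocal of the length of a shortest non-zero vector of $x$. This is a proper continuous function on $X$, and $\hgt\gg1$.

Let $x,x'\in X$ be given by lattices $\Lam,\Lam'$ in planes $W,W'$, and let $M:W\otimes W'\to R_2$ be multiplication. Call $t\in\Lam\otimes\Lam'$ \emph{unimodular} if $t=v_1\otimes v_2'-v_2\otimes v_1'$ for some bases of $\Lam$ and $\Lam'$. These bases have the same slope exactly when $Mt=0$. Define
\[
D(x,x')=\inf\{\|Mt\|:t\text{ unimodular}\}.
\]

\begin{lemma}\label{lem:D}
The infimum is attained, $D$ is continuous, and $D(x,x')=0$ exactly when $x$ and $x'$ are in the same class. If $t\ne\pm t'$ are unimodular, then
\begin{equation}\label{eq:second}
\max(\|Mt\|,\|Mt'\|)\gg\bigl(\hgt(x)\hgt(x')\bigr)^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
A unimodular tensor is a sum of two orthogonal decomposable tensors, of norms $s\ge1$ and $1/s$. By \eqref{eq:mult} we get $\|t\|\ll1+\|Mt\|$. So, locally uniformly in $(x,x')$, only finitely many $t$ compete in the infimum. This proves the first sentence.

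For \eqref{eq:second} we may assume that $\|Mt\|,\|Mt'\|\le1$, so that $t$ and $t'$ are bounded. They are linearly independent. Using reduced bases, we see that non-zero vectors of $\Lam\otimes\Lam'$ have length $\gg h^{-1}$, where $h=\hgt(x)\hgt(x')$. Hence $\|t\wedge t'\|\gg h^{-2}$.

The determinant is a quadratic form on the complex span of $t$ and $t'$. So there is a decomposable complex tensor $t''=zt+z't'$ with $\max(|z|,|z'|)=1$. By \eqref{eq:mult},
\[
\|Mt\|+\|Mt'\|\ge\|Mt''\|\gg\|t''\|\gg\|t\wedge t'\|\gg h^{-2}.\qedhere
\]
\end{proof}

\subsection{The contraction hypothesis}
Say that a function $F\ge0$ is \emph{contracted} if $F(gy)\asymp F(y)$ for $g\in\supp\mu$, and if there are $n_0$, $C$ and $\varrho<1$ with $\mathrm A^{n_0}F\le\varrho F+C$. The first function below is the one used in \cite[\S5]{SS}.

\begin{proposition}\label{prop:contract}
There are $\delta,C_1>0$ such that $\hgt^{4\delta}$ is contracted on $X$, and
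\[
F(x,x')=D(x,x')^{-\delta}+C_1\bigl(\hgt(x)^{4\delta}+\hgt(x')^{4\delta}\bigr)
\]
is contracted on the set of pairs in different classes.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:growth}, for some $n_0$ the functions
\[
g\mapsto\log\frac{\|gf\|}{\|f\|\,\|\wedge^2g\|^{k/2}}\qquad(k\in\{1,2\},\ 0\ne f\in R_k)
\]
have $\mu^{*n_0}$-integral at least $1$. They are uniformly bounded on $\supp\mu^{*n_0}$. By Taylor's formula, for small $\delta$ and for $\delta'\in\{\delta,4\delta\}$,
\begin{equation}\label{eq:taylor}
\int\Bigl(\frac{\|gf\|}{\|\wedge^2g\|^{k/2}}\Bigr)^{-\delta'}d\mu^{*n_0}(g)\le(1-\delta/2)\|f\|^{-\delta'}.
\end{equation}

To give $g\Lam$ covolume one, we divide it by at most $\|\wedge^2g\|^{1/2}$. Let $v$ be a shortest vector of $\Lam$. Every vector of $\Lam$ outside $\Z v$ has length at least $1$, so its normalised image has length $\gg1$. Applying \eqref{eq:taylor} to $v$ gives
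\[
\mathrm A^{n_0}\hgt^{4\delta}\le(1-\delta/2)\hgt^{4\delta}+C .
\]
In the same way, let $t$ realise $D(x,x')>0$. Apply \eqref{eq:taylor} to $Mt$, and \eqref{eq:second} to all unimodular tensors other than $\pm t$. This gives
\[
\mathrm A^{n_0}D^{-\delta}(x,x')\le(1-\delta/2)D(x,x')^{-\delta}+C\bigl(\hgt(x)\hgt(x')\bigr)^{2\delta}.
\]
The last term is at most $C(\hgt(x)^{4\delta}+\hgt(x')^{4\delta})$, so we may take $C_1=4C/\delta$ and $\varrho=1-\delta/4$. Finally, an element of $\supp\mu$ changes $\hgt$ and $D$ by bounded factors.
\end{proof}

Iterating the contraction and using Markov's inequality, we obtain for $x,x'$ in different classes
\begin{equation}\label{eq:repel}
\limsup_{k\to\infty}\ \mu^{*kn_0}\{g:D(gx,gx')<\eps\}\ll\eps^\delta .
\end{equation}
The implied constant does not depend on $x$ and $x'$.

\begin{lemma}\label{lem:classes}
If $x,x'$ are in the same class, then $\hgt(x)\asymp\hgt(x')$ and $D(x,\cdot)\asymp D(x',\cdot)$. Every class is compact, and only countably many classes are arithmetic.
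\end{lemma}

\begin{proof}
Let $J:W\to W'$ be the linear map matching two bases of equal slope. Then $v\cdot Jw=w\cdot Jv$ in $R_2$ for all $v,w\in W$. By \eqref{eq:mult}, the ratio $\|Jv\|/\|v\|$ is constant up to a bounded factor. Since $J$ preserves area, this ratio is $\asymp1$, and $\hgt(x)\asymp\hgt(x')$. For a third plane $W''$ and $t\in W\otimes W''$ we have $v\cdot M((J\otimes1)t)=Jv\cdot Mt$ in $R_3$. With \eqref{eq:mult}, this compares $D(x,\cdot)$ with $D(x',\cdot)$. Classes are closed by Lemma~\ref{lem:D}, and hence compact.

Now let $x,x'$ be in different classes, and suppose that each of their orbits meets at most $N$ classes. Any pair of classes which the walk can reach from $(x,x')$ can be reached in at most $N^2$ steps. So $D(gx,gx')\le C_ND(x,x')$ for every product $g$ of elements of $\supp\mu$. By \eqref{eq:repel}, $D(x,x')\gg C_N^{-1}$. As $D$ is continuous and vanishes on the diagonal, a set of representatives of such classes is discrete, and so countable.
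\end{proof}

We fix a countable set $\cA\subset X$ of representatives of the arithmetic classes.

\section{The limit measures are non-atomic -- Proof of Theorem \ref{thm:full}(b)}\label{sec:atoms}

Estimate \eqref{eq:repel} separates points in different classes, but these points may lie above different frames. To use it along the fibres we need pairs whose frames stay close. They come from the following form of Furstenberg's lemma on limits of projective maps \cite{Fu}.

\begin{lemma}\label{lem:partition}
Let $\bar\nu$ be a probability measure on $E$ and let $\eps>0$. There is a finite partition $\mathcal P$ of $E$ into Borel sets of positive measure such that, for every $g\in G$,
\[
\sum_{P\in\mathcal P}\frac1{\bar\nu(P)}\int_P\int_P\dist(g\e,g\e')\,d\bar\nu(\e)\,d\bar\nu(\e')\le\eps .
\]
\end{lemma}

\begin{proof}
Every sequence $g_i$ in $G$ has a subsequence along which $g_iv/\|g_iv\|$ converges for all $v\ne0$. To see this, take a limit of $g_i/\|g_i\|$, and repeat with the restrictions of the $g_i$ to the kernel of the limit. The same holds in $\wedge^2V$. The frame $g\e$ is a continuous function of the directions of $ge$ and $ge\wedge ge'$. So the maps $\e\mapsto g\e$ form a relatively compact family in $L^1(\bar\nu;E)$. Choose finitely many step functions such that each member of the family is within $\eps/2$ of one of them. Take a partition on whose cells all these step functions are almost everywhere constant.
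\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}(b)]
The function $(b,\e,L)\mapsto\nu_{b,\e}(\{L\})$ is $T$-invariant, hence constant. Suppose that it is positive. Then $\nu_{b,\e}$ is almost surely supported on exactly $k$ points, for some $k$. Choose a compact set $K$ of pasts $(b^-,\e,L)$, of measure greater than $1-\frac1{4(k+1)}$, which has at most $k$ points above each $(b^-,\e)$.

Let $\eps>0$. We claim that there are $l$ and $\rho>0$ with the following property. Among any $k+1$ points of $K$ which have the same letters $b_{1-l},\dots,b_0$, and whose frames are within $\rho$ of one another, some two satisfy $D<\eps$. Otherwise, letting $l\to\infty$ and $\rho\to0$, we would get $k+1$ points of $K$ above the same $(b^-,\e)$, with $D\ge\eps$ for each pair. These would be distinct, contrary to the choice of $K$.

Take $\mathcal P$ from Lemma~\ref{lem:partition}, with $\rho/(4(k+1)^2)$ in place of $\eps$. Choose a cell $P$ with probability $\bar\nu(P)$. Then choose $y_0,\dots,y_k$ independently, according to $\nu$ conditioned on $P\times X_2$. Each $y_i$ has law $\nu$. The law of each pair is absolutely continuous with respect to $\nu\otimes\nu$, so almost surely the $y_i$ lie in different classes.

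Let $c\in B$ be independent of these choices, and let $n\ge l$. The law of $(c_{n-l+1},\dots,c_n,c_n^1y_i)$ is that of $(b_{1-l},\dots,b_0,y)$ under $\hat\nu$. So with probability at least $3/4$, all $k+1$ of these tuples extend to points of $K$. By the choice of $\mathcal P$, with probability at least $3/4$ the frames of the $c_n^1y_i$ are within $\rho$ of one another. Hence for all $n\ge l$,
\[
\sum_{i<j}\bP\bigl(D(c_n^1y_i,c_n^1y_j)<\eps\bigr)\ge\tfrac12 .
\]
By \eqref{eq:repel} and Fatou's lemma, the upper limit of the left side along multiples of $n_0$ is $\ll k^2\eps^\delta$. This is a contradiction for small $\eps$.
\end{proof}

\section{Individual trajectories -- Proof of Theorem \ref{thm:full}(c)}\label{sec:traj}

For \S\ref{sec:cf} we must allow the starting point to depend on $b$ in a mild way. Given $b$, call two sequences $y_n=(\e_n,L_n)$ and $y_n'=(\e_n',L_n')$ \emph{asymptotic} if $\dist(\e_n,\e_n')\to0$, if $L_n'=h_nL_n$ with $h_n\to1$, and if
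\[
D(y_n,b_n^1x')/D(y_n',b_n^1x')\to1\quad\text{for every }x'\in\cA .
\]

\begin{definition}\label{def:pred}
Let $B'\subset B$ be measurable. A measurable map $y$ from $B'$ to the non-arithmetic points of $Y$ is \emph{predictable} if there are measurable functions $y_n=y_n(b_1,\dots,b_n)$, with values in $Y$, such that for almost every $b\in B'$ and every $j\ge0$ the sequences $b_n^{n-j+1}y_{n-j}$ and $b_n^1y(b)$ are asymptotic.
\end{definition}

Constant non-arithmetic maps are predictable. So the next proposition contains Theorem~\ref{thm:full}(c). Let $\chi$ be the law of $(b_1,[\xi_b])$.

\begin{proposition}\label{prop:traj}
Let $y$ be predictable on $B'$. For almost every $b\in B'$, the empirical measures of the sequence
\[
\bigl(b_{n+1},\,[\xi_{S^nb}],\,b_n^1y(b)\bigr)
\]
are tight, and each accumulation point has the form $\chi\otimes\bar\nu\otimes m$ with $\bar\nu$ stationary.
\end{proposition}

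\begin{proof}
We may replace $b_n^1y(b)$ by $y_n$. We use repeatedly that averages of bounded martingale differences tend to zero almost surely. Splitting into residue classes, the same is true for bounded variables which depend on $b_1,\dots,b_{n+l}$ and have mean zero given $b_1,\dots,b_n$, where $l$ is fixed.

\emph{Step 1: recurrence.} Let $F$ be one of the contracted functions of Proposition~\ref{prop:contract}. Accordingly let $z_n=y_n$, or $z_n=(y_n,b_n^1x')$ with $x'\in\cA$. For $M\in\N$ put $f=\log(1+F/M)$. By Jensen's inequality,
\[
\mathrm A^{n_0}f-f\le\frac{C-(1-\varrho)F}{M+F}\le\frac CM-\frac{1-\varrho}2\,\mathbf 1_{\{F\ge M\}} .
\]
The variables $f(b_{n+n_0}^{n+1}z_n)-\mathrm A^{n_0}f(z_n)$, taken to be $0$ when $F(z_n)=\infty$, are bounded and have conditional mean zero. On $B'$, $f(z_n)$ is finite for large $n$, and $f(z_{n+n_0})-f(b_{n+n_0}^{n+1}z_n)\to0$. Summing over $n$ and using $f\ge0$, we get almost surely on $B'$
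\[
\limsup_{N\to\infty}\frac1N\#\{n\le N:F(z_n)\ge M\}\ll\frac1M .
\]
With $F=\hgt^{4\delta}$ this gives tightness.

Let $\nu$ be an accumulation point of the empirical measures of $y_n$. Let $x_1',\dots,x_k'\in\cA$ represent a finite $\Ga$-orbit of classes. By Lemma~\ref{lem:classes}, $\min_iD(y_n,x_i')\asymp\min_iD(y_n,b_n^1x_i')$. So the bound for the second contracted function shows that $\nu$ gives no mass to these classes. As $\cA$ is countable, $\nu$ gives no mass to the set of arithmetic points.

\emph{Step 2: the limit on $Y$.} For $f\in C_c(Y)$, the averages of $f(b_{n+1}y_n)-\mathrm Af(y_n)$ tend to zero, and $f(b_{n+1}y_n)-f(y_{n+1})\to0$. Using a countable dense set of $f$, we see that almost surely every such $\nu$ is stationary. Almost every ergodic component of $\nu$ gives no mass to the arithmetic points. By the argument following Theorem~\ref{thm:full}, it then gives no mass to any class. Parts (a) and (b) now show that $\nu=\bar\nu\otimes m$.

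\emph{Step 3: independence from the future.} Let $f\in C_c(Y)$ and let $\psi$ be a bounded function of finitely many letters. The averages of $(\psi(S^nb)-\int\psi\,d\beta)f(y_n)$ tend to zero almost surely. By $L^1$ approximation and Birkhoff's theorem, this extends to every bounded measurable $\psi$. Apply it to countable dense sets of $f$ and of continuous functions $\psi$ of $(b_1,[\xi_b])$.
\end{proof}

\section{Diophantine approximation -- Proof of Theorem \ref{thm:cf}}\label{sec:cf}

\subsection{From trajectories to geodesics}
If $\{a_tu_\alpha\Z^2\}_{t\ge0}$ equidistributes in $(X_2,m)$, then $\alpha$ is normal; see \cite[\S13]{SW}. For independent $v_1,v_2\in V$, let $y(v_1,v_2)\in Y$ consist of their Gram--Schmidt frame and the lattice they span, rescaled to covolume one.

\begin{lemma}\label{lem:geod}
Assume \eqref{P}. Let $b\mapsto y(v_1(b),v_2(b))$ be predictable on $B'$. Then $\alpha=\xi_b(v_2)/\xi_b(v_1)$ is normal for almost every $b\in B'$.
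\end{lemma}

\begin{proof}
For $\e=(e,e')$ put $s(\xi,\e)=\xi(e')/\xi(e)$. Write $b_n^1y(v_1,v_2)=(\e_n,L_n)$. The first coordinate of a vector of $u_{s(\xi_{S^nb},\e_n)}L_n$ is proportional to the value of $\xi_{S^nb}$ on the corresponding vector of $V$. Also $b_n^1v_1$ corresponds to a horizontal vector. Hence
\[
u_{s(\xi_{S^nb},\e_n)}L_n=a_{t_n}u_\alpha\Z^2,\qquad\text{where }t_{n+1}-t_n=\sigma(b_{n+1},\e_n).
\]
For $f\in C_c(X_2)$ define
\[
\tilde f(g,\xi,\e,L)=\int_0^{\sigma(g,\e)}f(a_tu_{s(\xi,\e)}L)\,dt .
\]
The sum of $\tilde f$ over the terms $0\le n<N$ of the sequence in Proposition~\ref{prop:traj} is $\int_{t_0}^{t_N}f(a_tu_\alpha\Z^2)\,dt$. The function $\tilde f$ is bounded. It is continuous off the set $\{\xi(e)=0\}$, which is null for every measure $\chi\otimes\bar\nu\otimes m$ by \eqref{P}. Its integral against such a measure is $m(f)\int\sigma\,d\mu\,d\bar\nu$, and the last factor is at least $2\lambda$, as in \eqref{eq:pos}. Along any subsequence on which the empirical measures converge, $t_N/N$ tends to this factor. Therefore $t_N\to\infty$ and
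\[
\frac1{t_N}\int_0^{t_N}f(a_tu_\alpha\Z^2)\,dt\to m(f).
\]
The increments of $t_N$ are bounded, so the geodesic equidistributes.
\end{proof}

We no longer assume \eqref{P}, and we may assume that $\cF$ is not a point. A non-constant rational function on $\cF$ is a quotient of two elements of some $R_k$. By Lemma~\ref{lem:growth}, all our results apply with $R_k$ in place of $V$, and then $R_{2k}$ takes the place of $R_2$. So Lemma~\ref{lem:geod} proves Theorem~\ref{thm:cf} for rational $\phi$. For general $\phi$, we will show that its Taylor polynomial at $\xi_b$ is predictable.

\subsection{Zooming in on jets}
Let $\dist$ be the sine of the angle on $\bP V^*$. Fix $C_0>0$ with $\|g\|\|g^{-1}\|\le e^{C_0}$ on $\supp\mu$. By Lemma~\ref{lem:01}, $[\xi_b]$ is almost surely a smooth point of $\cF$. In the rest of this section $b$ is typical, $n$ is large, and $g=b_n^1$. Implied constants may depend on everything except $n$ and $\eta$. By \eqref{eq:osel}, for unit $\eta\in V^*$,
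\begin{equation}\label{eq:zoom}
\|\eta g\|\,\dist([\eta g],[\xi_b])\le e^{-\lambda n}\|g\| .
\end{equation}

\begin{lemma}\label{lem:jet}
Let $R'\subset R_k$ be a subspace on which the map taking the $j$-jet along $\cF$ at $[\xi_b]$ is injective. Then for large $n$ and all $f\in R'$,
\[
\|gf\|\ge e^{-(j+1)C_0n}\|g\|^k\|f\| .
\]
\end{lemma}

\begin{proof}
By Taylor's formula there is a unit vector $\eta$ above $\cF$, within $e^{-C_0n}$ of $\xi_b$, with $|f(\eta)|\gg e^{-jC_0n}\|f\|$. The constant is uniform on $R'$. By \eqref{eq:osel},
\[
\|\eta g^{-1}\|\le\|\xi_bg^{-1}\|+e^{-C_0n}\|g^{-1}\|\le e^{o(n)}\|g\|^{-1}.
\]
Now use $(gf)(\eta g^{-1})=f(\eta)$.
\end{proof}

It is essential that the exponent here does not depend on the degree $k$.

\begin{lemma}\label{lem:null}
The zero set of a non-zero analytic function on a connected open subset of the smooth part of $\cF$ is $\kappa$-null.
\end{lemma}

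\begin{proof}
Suppose not. Then there are a compact set $Z$ of positive measure, an integer $j$, and an analytic function $f$ on a neighbourhood of $Z$ in an affine chart, such that $f$ vanishes on $Z$ and has non-zero $j$-jet along $\cF$ at each point of $Z$. By \eqref{eq:levy}, we may take a typical $b$ with $[\xi_b]\in Z$ and $\kappa(Zg^{-1})\to1$.

Choose $k\ge j$ with $k\lambda>(j+1)C_0$. Let $P$ be the Taylor polynomial of $f$ of degree $k$ at $[\xi_b]$, made homogeneous. For unit $\eta$ above $Z$ we have $|P(\eta)|\ll\dist([\eta],[\xi_b])^k$. By \eqref{eq:zoom} and Lemma~\ref{lem:jet}, for unit $\eta$ above $Zg^{-1}$,
\[
|(gP)(\eta)|\ll e^{-k\lambda n}\|g\|^k=o(\|gP\|).
\]
This contradicts \eqref{eq:small}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cf}}
We may assume that $\cU$ lies in an affine chart $\{[\eta]:\eta(v_0)\ne0\}$. The smooth part of $\cF\cap\cU$ has countably many connected components. On a component where $\phi$ agrees with a rational function on some open set, it does so everywhere by analytic continuation, and the theorem is already proved. Let $\cU'$ be any other component, and put $B'=\{b:[\xi_b]\in\cU'\}$.

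Fix $k\ge3$ with $k\lambda>4C_0$. We work with $2$-lattices in $R_k$, and $\cA$ now refers to this space. Let $P_\xi\in R_k$ be the Taylor polynomial of $\phi$ of degree $k$ at $\xi$, made homogeneous with $v_0$, and write $P=P_{[\xi_b]}$. Then $P(\xi_b)/v_0^k(\xi_b)=\phi([\xi_b])$. By Lemma~\ref{lem:geod}, it is enough to show that $b\mapsto y(v_0^k,P)$ is predictable on a conull subset of $B'$.

\emph{Lower bounds.} The functions $1,\phi$ are linearly independent on $\cU'$. If $w_1,w_2$ is a basis of some $x'\in\cA$, then the functions $w_i/v_0^k$ and $\phi w_i/v_0^k$ ($i=1,2$) are linearly independent too, because $\phi$ is not rational. We use the standard criterion by generalised Wronskians: $r$ independent analytic functions on a connected manifold have independent $(r-1)$-jets outside a proper analytic subset. By Lemma~\ref{lem:null}, for almost every $b\in B'$ the $3$-jets at $[\xi_b]$ of each of these countably many families are independent. Replacing $\phi$ by $P/v_0^k$ does not change these jets. So Lemma~\ref{lem:jet} gives, for real $s,s'$ and for $w,w'$ in the plane of $x'$,
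\begin{equation}\label{eq:lower}
\begin{aligned}
\|g(sv_0^k+s'P)\|&\gg e^{-4C_0n}\|g\|^k(|s|+|s'|),\\
\|g(wv_0^k+w'P)\|&\gg e^{-4C_0n}\|g\|^{2k}(\|w\|+\|w'\|).
\end{aligned}
\end{equation}
The constants do not depend on $s,s',w,w'$. In particular $y(v_0^k,P)$ is defined and is not arithmetic.

\emph{The predictions.} Choose measurably a unit $\eta$ with $\|\eta g\|=\|g\|$, and let $\xi_n=[\eta g]$. Put $y_n=g\,y(v_0^k,P_{\xi_n})$ when this is defined, and let $y_n$ be a fixed point of $Y$ otherwise. Then $y_n$ depends only on $b_1,\dots,b_n$.

By \eqref{eq:zoom}, $\dist(\xi_n,[\xi_b])\le e^{-\lambda n}$. Fix $j\ge0$ and put $\Delta=P_{\xi_{n-j}}-P$. The derivatives of order $i\le k$ of $\Delta/v_0^k$ at $[\xi_b]$ are $O(e^{-(k+1-i)\lambda n})$. So for unit $\eta$,
\[
|\Delta(\eta)|\ll\sum_{i=0}^ke^{-(k+1-i)\lambda n}\dist([\eta],[\xi_b])^i ,
\]
and \eqref{eq:zoom} gives
\begin{equation}\label{eq:upper}
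\|g\Delta\|\ll e^{-k\lambda n}\|g\|^k .
\end{equation}

\emph{Comparison.} Since $k\lambda>4C_0$, the error \eqref{eq:upper} is negligible against \eqref{eq:lower}. By the first line of \eqref{eq:lower}, the linear map sending $(gv_0^k,gP)$ to $(gv_0^k,gP_{\xi_{n-j}})$ differs from the inclusion by $o(1)$ in norm. So the two frames approach each other, the two lattices differ by a matrix tending to the identity, and the ratio of the two covolumes tends to $1$. By the second line, replacing $P$ by $P_{\xi_{n-j}}$ multiplies $\|Mt\|$ by $1+o(1)$, uniformly over the unimodular tensors $t$ which define the distance $D$ to $gx'$.

Hence $b_n^{n-j+1}y_{n-j}$ and $b_n^1y(v_0^k,P)$ are asymptotic. This proves predictability, and with it Theorem~\ref{thm:cf}.\qed

\end{document}
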